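\documentclass[12pt, reqno]{amsart}
\usepackage{amsfonts, amsthm, amsmath, amssymb}
\usepackage{hyperref}
\usepackage[margin=3.2cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\0}{\mathbf{0}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\codim}{codim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{summary}{Summary of the contents}

\title[Rational surfaces by degeneration]{Rational surfaces on smooth hypersurfaces by degeneration}
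\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Browning and Yamagishi proved that the space of degree $e$ morphisms from $\PP^2$ to a smooth degree $d$ hypersurface in $\PP^{n-1}$ is irreducible of the expected dimension when $n>2^d(d-1)(de+1)$. We give a short proof, consisting of one degeneration and a dimension count. It also applies for every $e$ once $n>6d^2$.
\end{abstract}

\maketitle
\thispagestyle{empty}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

A morphism from a projective space to a hypersurface is a solution of an explicit system of polynomial equations, and a basic problem is to decide when the solutions form an irreducible variety of the predicted dimension. This paper concerns morphisms $\PP^2\to X$, where $X\subset\PP^{n-1}$ is an arbitrary smooth hypersurface of degree $d\geq 2$. The known results come from analytic number theory. Our purpose is to show that textbook algebraic geometry gives a much shorter proof, under a weaker assumption on $n$.

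For rational curves, Riedl and Yang \cite{RY} treat general hypersurfaces in almost the whole Fano range, while Browning and Vishe \cite{BV} treat all smooth hypersurfaces with $n$ exponentially large in $d$, by the circle method over $\FF_q(u)$. Browning and Yamagishi \cite{BY} carried the latter approach over to the space $\Mor_e(\PP^2,X)$ of degree $e$ morphisms $\PP^2\to X$. If $f$ is a form defining $X$, a point of this space is an $n$-tuple $g$ of ternary forms of degree $e$, taken up to scaling, which has no base point and satisfies $f(g)=0$. This amounts to $R$ equations in $N$ unknowns, where
\begin{equation}\label{eq:NR}
N=n\binom{e+2}{2},\qquad R=\binom{de+2}{2},
\end{equation}
and so the {\em expected dimension} is $\mu(e)=N-R-1$. According to \cite[Thm.~1.2]{BY}, in characteristic $0$ or greater than $d$ the space $\Mor_e(\PP^2,X)$ is irreducible of dimension $\mu(e)$ whenever
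\begin{equation}\label{eq:BY}
n>2^d(d-1)(de+1).
\end{equation}
The proof spreads out to a finite field, counts points using Weyl differencing, Davenport's shrinking lemma and a mean value estimate, and ends with the Lang--Weil bound.

Mishra \cite{M} has extended that proof to morphisms from $\PP^r$, with a condition which reduces to \eqref{eq:BY} when $r=2$. He also reports forthcoming work of Hase-Liu on arbitrary projective sources, in a range quadratic in the degree, based on the function field version of Birch's theorem in \cite{HL}. We have not seen that work, and we claim no priority for a quadratic range.

We shall prove the following result.

\begin{theorem}\label{t:main}
Fix integers $d\geq 2$ and $e\geq 1$, and an algebraically closed field $K$ of characteristic $0$ or greater than $d$. Assume that
\begin{equation}\label{eq:n}
n>\min\left\{6d^2,\ d^2+\binom{de+2}{2}\right\}.
\end{equation}
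Then, for every smooth degree $d$ hypersurface $X\subset\PP^{n-1}$ over $K$, the scheme $\Mor_e(\PP^2,X)$ is non-empty, irreducible and normal, of dimension $\mu(e)$.
\end{theorem}

This contains the theorem of Browning and Yamagishi, since \eqref{eq:BY} implies \eqref{eq:n}. Indeed, for $d\geq 3$ the right hand side of \eqref{eq:BY} is at least $8(d^2-1)\geq 6d^2$. For $d=2$ it is $12$, $20$ or at least $28$, according as $e=1$, $e=2$ or $e\geq 3$, whereas that of \eqref{eq:n} is $10$, $19$ or $24$.

The space $\Mor_1(\PP^2,X)$ maps onto the Fano variety of planes $F_2(X)$ with fibres isomorphic to $\mathrm{PGL}_3$, which gives the following consequence.

\begin{corollary}
With $K$ and $X$ as above, $F_2(X)$ is irreducible of dimension $3n-\binom{d+2}{2}-9$ whenever $n>d^2+\binom{d+2}{2}$.
\end{corollary}

In characteristic $0$ this is known in the wider range $n\geq d^2+d+3$, by work of Beheshti and Riedl \cite[Thm.~1.3]{BR}. Since the dimension in the corollary cannot be negative, the quadratic growth in $d$ in Theorem~\ref{t:main} is unavoidable.

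\medskip

The proof runs as follows. The coefficients of $g$ are vectors $\x_a\in K^n$, indexed by the lattice points $a$ of a triangle. We replace $\x_a$ by $t^{a\cdot a}\x_a$ and let $t\to 0$. By convexity, each limiting equation involves only the corners of one unit square. We can then introduce the vectors $\x_a$ one at a time. Each brings at most $d^2$ new equations, which are transverse away from a locus of codimension at least $n-d^2+1$, and this locus shares variables with at most $4d^2$ of the earlier equations. It follows by induction that the limiting system is a complete intersection which is non-singular in codimension one. The original system inherits this property, and irreducibility follows from Serre's criterion.

Several ingredients have precedents. The terms surviving in the limit come from {\em balanced} decompositions of the exponents, which are used in \cite[Sect.~5]{BY} and in \cite{M} to choose a pattern of Weyl differencing. They also occur as leading monomials in work of Bruschek, Mourtada and Schepers \cite{BMS} on arc spaces. Degeneration by convex weights is a standard tool, for which see Sturmfels \cite{St}. Lemma~\ref{l:local} uses Birch's device \cite{B} of restricting to a diagonal, as does \cite[Lemma~4.5]{BY}. Beheshti and Riedl \cite{BR} build linear spaces one vector at a time, and bound the failure of transversality by running over linear combinations of the equations. Finally, the step in which we discard the neighbouring equations imitates the proof of the Lov\'asz local lemma \cite{EL}. No result from these works is used below.

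\begin{summary}
Section~\ref{s:prelim} recalls a standard criterion for a cone to be irreducible. In Section~\ref{s:red} we use it to deduce Theorem~\ref{t:main} from a bound for a singular locus, stated as Theorem~\ref{t:2}. Section~\ref{s:deg} constructs the degeneration and proves the transversality estimate, and Section~\ref{s:proof} carries out the induction.
\end{summary}

\section{Preliminary facts about cones}\label{s:prelim}

For a locally closed set $Y\subset\AA^N$ we write $\codim Y=N-\dim Y$, with $\codim\emptyset=\infty$. A {\em cone} is a non-empty closed subset of $\AA^N$ that is stable under scaling. Every irreducible component of a cone $Y$ passes through the origin. Hence Krull's principal ideal theorem gives
\begin{equation}\label{eq:krull}
\dim\left(Y\cap\{h_1=\dots=h_\ell=0\}\right)\geq \dim Y-\ell,
\end{equation}
for any forms $h_1,\dots,h_\ell$ of positive degree.

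Given a system $\bH$ of $s$ forms of degree $d$ on $\AA^N$, let $Z(\bH)$ be its scheme of zeros and put
$$
\Sigma(\bH)=\{\x\in Z(\bH): \text{the Jacobian matrix of $\bH$ at $\x$ has rank less than $s$}\}.
$$
We call $\bH$ {\em good} if $\codim\Sigma(\bH)\geq s+2$. In particular, the empty system is good.

\begin{lemma}\label{l:serre}
If $\bH$ is a good system of $s$ forms, then $Z(\bH)$ is normal and irreducible of codimension $s$.
\end{lemma}

\begin{proof}
Each component of $Z(\bH)$ has codimension at most $s$, and so does not lie in $\Sigma(\bH)$. Away from $\Sigma(\bH)$, the Jacobian criterion shows that $Z(\bH)$ is smooth of codimension $s$. Thus $Z(\bH)$ is a complete intersection which is regular in codimension one, and it is normal by Serre's criterion \cite[Prop.~II.8.23]{H}. Its local ring at the origin is therefore a domain. Since every component contains the origin, there is only one.
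\end{proof}

\section{Reduction to a bound for the singular locus}\label{s:red}

From now on we assume the hypotheses of Theorem~\ref{t:main}. As $d!$ is invertible in $K$, there is a symmetric $d$-linear form $\Gamma$ on $K^n$ with $f(\y)=\Gamma(\y,\dots,\y)$. The smoothness of $X$ and Euler's identity give
\begin{equation}\label{eq:smooth}
\Gamma(\y,\dots,\y,\,\cdot\,)=d^{-1}\nabla f(\y)\neq\0\qquad\text{for all $\y\neq\0$}.
\end{equation}

We index the monomials of degree $e$ in $u,v,w$ by the triangle
$$
A_e=\{(i,j)\in\ZZ^2: 0\leq j\leq i\leq e\},
$$
letting $(i,j)$ correspond to $u^{e-i}v^{i-j}w^j$. Multiplication of monomials then corresponds to addition of indices. An $n$-tuple $g$ of ternary forms of degree $e$ becomes a point $\x=(\x_a)_{a\in A_e}$ of $\AA^N$, where $\x_a\in K^n$ is the coefficient of the monomial with index $a$. By a {\em decomposition} of $m\in A_{de}$ we mean an ordered tuple $(a_1,\dots,a_d)\in A_e^d$ with sum $m$. The coefficient of $f(g)$ with index $m$ is
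\begin{equation}\label{eq:F}
F_m(\x)=\sum_{a_1+\dots+a_d=m}\Gamma(\x_{a_1},\dots,\x_{a_d}),
\end{equation}
the sum being over all decompositions of $m$. The next result is proved in Section~\ref{s:proof}.

\begin{theorem}\label{t:2}
The system of $R$ forms $\bF=(F_m)_{m\in A_{de}}$ is good.
\end{theorem}

\begin{proof}[Deduction of Theorem~\ref{t:main}]
By Lemma~\ref{l:serre}, the subscheme of $\PP^{N-1}$ defined by $\bF$ is normal and irreducible of dimension $N-R-1=\mu(e)$. It contains $\Mor_e(\PP^2,X)$ as an open subscheme, so it only remains to exhibit one morphism.

Suppose that $f$ vanishes on the span of linearly independent vectors $\y_1,\dots,\y_s$, where $0\leq s\leq 2$. As a polynomial in $t_1,\dots,t_s$, the expression $f(t_1\y_1+\dots+t_s\y_s+\y)$ has degree less than $d$. It therefore has at most $d^s$ coefficients, each a form of positive degree in $\y$. By \eqref{eq:krull} and \eqref{eq:n}, their common zeros form a cone of dimension at least $n-d^2>2$. We may choose $\y_{s+1}$ in this cone and outside the span of $\y_1,\dots,\y_s$, and then $f$ vanishes on the span of $\y_1,\dots,\y_{s+1}$. Starting from $s=0$, we obtain $\y_1,\y_2,\y_3$ spanning a plane in $X$, and $g=u^e\y_1+v^e\y_2+w^e\y_3$ is a point of $\Mor_e(\PP^2,X)$.
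\end{proof}

\section{Degeneration and a transversality estimate}\label{s:deg}

\subsection{Degeneration}
Floors, ceilings and the relation $\leq$ are applied to vectors coordinatewise. We call a decomposition $(a_1,\dots,a_d)$ of $m\in A_{de}$ {\em balanced} if
$$
\lfloor m/d\rfloor\leq a_\nu\leq\lceil m/d\rceil\qquad\text{for $1\leq \nu\leq d$}.
$$
Every $m=(i,j)\in A_{de}$ has a balanced decomposition with $a_d=\lceil m/d\rceil$, namely
\begin{equation}\label{eq:hermite}
a_\nu=\left(\left\lfloor\frac{i+\nu-1}{d}\right\rfloor,\left\lfloor\frac{j+\nu-1}{d}\right\rfloor\right).
\end{equation}
These points lie in $A_e$ because $0\leq j\leq i\leq de$, and they add up to $m$ by Hermite's identity. Let $G_m$ be the part of the sum \eqref{eq:F} that comes from balanced decompositions, and put $\bG=(G_m)_{m\in A_{de}}$.

\begin{lemma}\label{l:deg}
We have $\dim\Sigma(\bF)\leq\dim\Sigma(\bG)$.
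\end{lemma}

\begin{proof}
For any decomposition of $m$, expanding the scalar products gives
$$
\sum_{\nu=1}^d\bigl(a_\nu-\lfloor m/d\rfloor\bigr)\cdot\bigl(a_\nu-\lceil m/d\rceil\bigr)=\sum_{\nu=1}^d a_\nu\cdot a_\nu-\omega_m,
$$
where the integer $\omega_m$ does not depend on the decomposition. No integer lies strictly between the floor and the ceiling of a real number. Hence the left hand side is non-negative, and it vanishes exactly when the decomposition is balanced. It follows that
$$
F_{m,t}(\x)=t^{-\omega_m}F_m\bigl((t^{a\cdot a}\x_a)_{a\in A_e}\bigr)
$$
is a polynomial in $t$ and $\x$, with $F_{m,0}=G_m$.

Let $W\subset\PP^{N-1}\times\AA^1$ be the closed set defined by the forms $F_{m,t}$ and the $R\times R$ minors of their Jacobian matrix with respect to $\x$. Its fibre over $t=0$ is the projectivisation of $\Sigma(\bG)$. Its fibre over any $t\neq 0$ is isomorphic to the projectivisation of $\Sigma(\bF)$, since we have only rescaled the variables and the equations. The lemma follows from the upper semicontinuity of fibre dimension for the proper morphism $W\to\AA^1$.
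\end{proof}

\subsection{Transversality estimate}
For $a\in A_e$ we put
$$
M_a=\{m\in A_{de}:\lceil m/d\rceil=a\},\qquad Q_a=\{b\in A_e: a-b\in\{0,1\}^2\}.
$$
The sets $M_a$ partition $A_{de}$, and $1\leq\#M_a\leq d^2$. If $m\in M_a$, then $G_m$ involves only the vectors $\x_b$ with $b\in Q_a$. Writing $\nabla_a$ for the gradient with respect to $\x_a$, we consider the cone
$$
B_a=\{\x\in\AA^N:\text{the vectors $\nabla_aG_m(\x)$, for $m\in M_a$, are linearly dependent}\}.
$$
Its equations also involve only the $\x_b$ with $b\in Q_a$. The following lemma is the one place where the smoothness of $X$ is needed.

\begin{lemma}\label{l:local}
Let $a\in A_e$ and $k=\#M_a$. Then $\codim B_a\geq n-k+1$.
\end{lemma}

\begin{proof}
The set $B_a$ is the projection to $\AA^N$ of
$$
\Bigl\{(\x,\lambda)\in\AA^N\times\PP^{k-1}:\sum_{m\in M_a}\lambda_m\nabla_aG_m(\x)=\0\Bigr\}.
$$
It is therefore enough to show that the fibre $C_\lambda\subset\AA^N$ of this set over each $\lambda\in\PP^{k-1}$ has dimension at most $N-n$.

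Introduce scalar variables $T_b$ for $b\in A_e$. For $m\in M_a$, let $P_m=\sum T_{a_1}\cdots T_{a_d}$, summed over the balanced decompositions of $m$. By \eqref{eq:hermite}, some monomial in this sum contains $T_a$. Its coefficient is a multinomial coefficient dividing $d!$, and the exponent of $T_a$ is at most $d$, so that $\partial P_m/\partial T_a\neq 0$ over $K$. Moreover, every monomial $T_{b_1}\cdots T_{b_{d-1}}$ of $\partial P_m/\partial T_a$ satisfies $b_1+\dots+b_{d-1}=m-a$, so different $m$ contribute different monomials. Thus
$$
P=\sum_{m\in M_a}\lambda_m\frac{\partial P_m}{\partial T_a}
$$
is a non-zero form of degree $d-1$. Choose a non-zero point $c=(c_b)_{b\in A_e}$ with $P(c)\neq 0$, and consider the $n$-dimensional linear space $L=\{(c_b\y)_{b\in A_e}:\y\in K^n\}$. On $L$, the product rule and the symmetry of $\Gamma$ give
$$
\sum_{m\in M_a}\lambda_m\nabla_aG_m=P(c)\,\Gamma(\y,\dots,\y,\,\cdot\,).
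$$
By \eqref{eq:smooth}, the cone $C_\lambda$ meets $L$ only at the origin. As $L$ is defined by $N-n$ linear forms, \eqref{eq:krull} yields $\dim C_\lambda\leq N-n$.
\end{proof}

\section{Proof of Theorem \ref{t:2}}\label{s:proof}

By Lemma~\ref{l:deg}, it suffices to prove that $\bG$ is good. Starting from the empty system, we adjoin the blocks $(G_m)_{m\in M_a}$ one at a time, following the lexicographic order $\prec$ on $A_e$.

Fix $a\in A_e$. Let $\bH$ be the system of all $G_m$ with $m\in M_b$ for some $b\prec a$, and let $s$ be the number of these forms. Let $\bH^+$ be obtained from $\bH$ by adjoining the $k=\#M_a$ forms $G_m$ with $m\in M_a$. Assuming that $\bH$ is good, we must show that
\begin{equation}\label{eq:goal}
\codim\Sigma(\bH^+)\geq s+k+2.
\end{equation}
We treat separately the points outside $B_a$ and the points in $B_a$.

\subsection*{Points outside $B_a$}
The forms in $\bH$ do not involve $\x_a$, since $a\notin Q_b$ when $b\prec a$. Hence $\Sigma(\bH)=S\times\AA^n$ for a closed set $S\subset\AA^{N-n}$, where $\x_a$ is the coordinate on the second factor. Let $\x\in\Sigma(\bH^+)\setminus B_a$, and take a non-trivial linear relation among the gradients at $\x$ of the forms in $\bH^+$. Since $\x\notin B_a$, the $\x_a$-component of this relation shows that the $k$ new forms occur with coefficient zero. Therefore $\x\in\Sigma(\bH)$.

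Thus $\Sigma(\bH^+)\setminus B_a$ projects into $S$. On each fibre the $k$ new forms, viewed as polynomials in $\x_a$, vanish and have independent gradients. The fibres therefore have dimension at most $n-k$, and so
\begin{equation}\label{eq:off}
\codim\bigl(\Sigma(\bH^+)\setminus B_a\bigr)\geq\codim\Sigma(\bH)+k\geq s+k+2.
\end{equation}

\subsection*{Points in $B_a$}
Delete from $\bH$ the blocks indexed by those $b\prec a$ for which $Q_b$ meets $Q_a$. Let $\bH^-$ be the system that remains and let $\ell$ be the number of forms deleted. For a deleted block we have $b-a\in\{-1,0,1\}^2$, and just four of these nine vectors are lexicographically negative. Hence $\ell\leq 4d^2$. We also have $k\leq d^2$ and $\ell+k\leq R$, so that \eqref{eq:n} gives
\begin{equation}\label{eq:count}
\ell+2k\leq\min\{6d^2,\ d^2+R\}\leq n-1.
\end{equation}

Lemma~\ref{l:serre} shows that $\codim Z(\bH)=s$, whence $\codim Z(\bH^-)\geq s-\ell$ by \eqref{eq:krull}. Now $Z(\bH^-)$ and $B_a$ are defined by equations in disjoint sets of variables, so their codimensions add when we intersect them. Since $\Sigma(\bH^+)\subset Z(\bH^-)$, Lemma~\ref{l:local} and \eqref{eq:count} yield
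$$
\codim\bigl(\Sigma(\bH^+)\cap B_a\bigr)\geq(s-\ell)+(n-k+1)\geq s+k+2.
$$
Together with \eqref{eq:off}, this proves \eqref{eq:goal}. By induction $\bG$ is good, and Theorem~\ref{t:2} follows. \qed

\begin{remark}
The same proof applies to $\Mor_e(\PP^r,X)$ for any $r\geq 1$. One takes
$$
A_e=\{(i_1,\dots,i_r)\in\ZZ^r:0\leq i_r\leq\dots\leq i_1\leq e\},
$$
uses \eqref{eq:hermite} in each coordinate, and replaces $\{0,1\}^2$ by $\{0,1\}^r$ in the definition of $Q_a$. The proofs of Lemmas~\ref{l:deg} and~\ref{l:local} are unchanged. In the induction one has $k\leq d^r$ and $\ell\leq\frac12(3^r-1)d^r$, and the argument of Section~\ref{s:red} produces an $r$-plane in $X$ as soon as $n-d^r>r$. Hence, for every $e\geq 1$, the scheme $\Mor_e(\PP^r,X)$ is irreducible and normal of dimension $n\binom{e+r}{r}-\binom{de+r}{r}-1$, provided that
$$
n>\tfrac12(3^r+3)d^r.
$$
For rational curves this condition reads $n>3d$.
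\end{remark}

\end{document}
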